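\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\wto}{\rightharpoonup}

\title[A short proof of the scattering threshold for NLKG]{A short proof of the scattering threshold for the focusing nonlinear Klein-Gordon equation}
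\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L71, 35B40, 35B44}
\keywords{nonlinear Klein-Gordon equation, scattering, blow-up, potential well, conformal energy}

\begin{document}
\begin{abstract}
We give a short proof of the theorem of Ibrahim, Masmoudi and Nakanishi on scattering and blow-up below the threshold energy for the focusing nonlinear Klein-Gordon equation. It covers all dimensions, non-radial data, and the subcritical, $H^1$ critical and 2D exponential nonlinearities. It rests on two facts: failure of scattering is inherited by a weak limit, and a solution in the potential well lies in the well on every spacelike graph. No profile decomposition, long-time perturbation theory or Lorentz transform is used, and the Kenig-Merle scattering theorem for the critical wave equation is reproved rather than assumed.
\end{abstract}
\maketitle
\tableofcontents

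\section{Introduction}
\subsection{The problem and overview}
This paper is about the long-time behavior of finite energy solutions to
\begin{equation}\label{NLKG}
 \ddot u-\Delta u+u=f'(u),\qquad u:\R^{1+d}\to\R,\quad d\ge1,
\end{equation}
with a focusing potential $f\ge0$. The models are $f=|u|^q$ with $2_\star<q\le2^\star$, $q<\I$, where
\[
 2_\star=2+\tfrac4d,\qquad 2^\star=2+\tfrac4{d-2}\quad(d\ge3),\qquad 2^\star=\I\quad(d\le2),
\]
and $f=|u|^qe^{\ka u^2}$ with $q>4$ in the plane. The energy and the momentum are
\[
 E(u)=\int e(u)\,dx,\quad e(u)=\frac{\dot u^2+|\na u|^2+u^2}2-f(u),\qquad P(u)=-\int\dot u\na u\,dx .
\]

Payne and Sattinger \cite{PS} found that the data below a variational threshold fall into two classes: a potential well, where solutions are global, and its complement, where they blow up. Ibrahim, Masmoudi and Nakanishi \cite{IMN} proved that every solution in the well scatters. Their proof, completed in \cite{IMNc}, follows the scheme of Kenig and Merle \cite{KM}. Ground states are constructed in order to compare several virial functionals. A sequence of solutions is then approximated by sums of nonlinear profiles. This requires a long-time perturbation lemma, exotic Strichartz estimates in high dimensions, and a global analysis of the massless limit. The resulting critical element is excluded by a Lorentz transform and the virial identity if it is massive, and by the main theorem of \cite{KM} if it is massless. That theorem in turn uses self-similar variables and elliptic unique continuation; see \cite{BCLPZ} for its extension to $d\ge6$.

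Other arguments are known for radial solutions. Guo and Shen \cite{GS} adapted the method of Dodson and Murphy \cite{DM} to $d=2$, and pointed to the lack of an interaction Morawetz estimate as the obstacle to a new non-radial proof. G\'omez and Krieger \cite{GK} obtained effective bounds for the radial cubic equation in $d=3$. We know of no other proof of the full theorem.

We keep the notion of a critical element, but we construct it and exclude it differently.

The construction is based on the fact that \emph{failure of scattering is inherited by a weak limit} (Proposition \ref{inherit}). Given solutions whose space-time norms diverge, we stop each of them when its norm reaches a large fixed value. All Strichartz norms are then bounded a priori, so weak limits solve the equation. A pointwise inequality shows that finitely many weak limits account for nearly all of the norm, and Bessel's inequality bounds the sum of their energies. No approximate solution is built, so there is nothing to perturb, and the massless limit needs no separate treatment.

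The exclusion is based on the fact that \emph{the solution lies in the well on every spacelike graph} (Lemma \ref{graph}). Indeed, the energy flux through a graph $t=\phi(x)$ with $|\na\phi|\le1$ dominates the static energy of $u(\phi(x),x)$. On tilted planes this makes the virial identity coercive whatever the momentum is. On hyperboloids it makes the conformal identity coercive, which rules out finite time blow-up of a massless critical element.

We also compare the virial functionals directly, without minimizers, and use only Strichartz norms with equal exponents in space and time.

Much is borrowed. The critical element, Step 1 of Proposition \ref{cone} and the rescaling in Section \ref{end} follow \cite{KM}, and the blow-up proof is that of \cite{PS,IMN}. Orthogonal frames and their Bessel inequality come from Bahouri and G\'erard \cite{BG}. Lemma \ref{indep} is a mountain pass argument in the spirit of \cite{JT}. We use the splitting of Brezis and Lieb \cite{BL}, Hedberg's pointwise method \cite{He}, Kato's contraction in a weaker norm \cite{Ka}, and a commutator argument as in \cite{CET}. Virial identities along the velocity $P/E$ appear in \cite{DKM}, and stretching in one direction is used for a Hartree equation in \cite{CH}. Sobolev inequalities on hyperboloids enter Nakanishi's Morawetz estimate for the defocusing equation \cite{Na}. The conformal identity is due to Morawetz \cite{Mo}, and its form on hyperboloids to Ma and Huang \cite{MH}.

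\subsection{Main result}
\subsubsection{Variational setting}
For $\fy\in H^1(\R^d)$ let
\[
 F(\fy)=\int f(\fy)\,dx,\qquad J(\fy)=\tfrac12\|\fy\|_{H^1}^2-F(\fy).
\]
For $(\al,\be)\ne(0,0)$ such that
\begin{equation}\label{range}
 \al\ge0,\qquad 2\al+d\be\ge0,\qquad 2\al+(d-2)\be\ge0,
\end{equation}
put $\fy^\la(x)=e^{\al\la}\fy(e^{-\be\la}x)$, $K_{\al,\be}(\fy)=\p_\la J(\fy^\la)|_{\la=0}$, and
\begin{align*}
 m_{\al,\be}&=\inf\{J(\fy)\mid 0\ne\fy\in H^1,\ K_{\al,\be}(\fy)=0\},\\
 \K^+_{\al,\be}&=\{(u_0,u_1)\in H^1\times L^2\mid E(u_0,u_1)<m_{\al,\be},\ K_{\al,\be}(u_0)\ge0\},\\
 \K^-_{\al,\be}&=\{(u_0,u_1)\in H^1\times L^2\mid E(u_0,u_1)<m_{\al,\be},\ K_{\al,\be}(u_0)<0\}.
\end{align*}

\subsubsection{Nonlinear setting}
Write $Df(u)=uf'(u)$. Let $f\in C^2(\R)$ with $f(0)=f'(0)=0$, and suppose that for some $\ga>2_\star$ and $p_1>4/d$,
\begin{equation}\label{hyp}
 \begin{gathered}
 f\ge0,\qquad (D-\ga)f\ge0,\qquad (D-2)(D-\ga)f\ge0,\\
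 |f''(u)|\lec|u|^{p_1}\quad(|u|\le1).
 \end{gathered}
\end{equation}
In addition, one of the following is assumed.
\begin{enumerate}
\item[(S)] \emph{Subcritical case}: either $d=1$, or $|f''(u)|\lec|u|^{p_2}$ for $|u|\ge1$ with some $0<p_2<2^\star-2$.
\item[(C)] \emph{Critical case}: $d\ge3$ and $f(u)=|u|^{2^\star}/2^\star$.
\item[(E)] \emph{Exponential case}: $d=2$ and there is $\ka_0\ge0$ such that, as $|u|\to\I$, $f''(u)e^{-\ka u^2}\to0$ for all $\ka>\ka_0$ and $f(u)e^{-\ka u^2}\to\I$ for all $\ka<\ka_0$.
\end{enumerate}
Every nonlinearity treated in \cite{IMN} is of this kind. The H\"older conditions on $f''$ for $d\ge5$, and the condition $f/Df\to0$ in case (E), which are also imposed there, will not be needed.

\begin{thm}[{\cite[Theorem 1.1]{IMN}}]\label{main}
Under these assumptions, $m_{\al,\be}$ and $\K^\pm_{\al,\be}$ are the same for all $(\al,\be)$ in \eqref{range}, and \eqref{NLKG} is locally wellposed in $H^1\times L^2$. Let $u$ be a maximal strong solution.
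\begin{enumerate}
\item If its data lie in $\K^-_{\al,\be}$, its lifespan is finite in both time directions.
\item If its data lie in $\K^+_{\al,\be}$, it is global, and there are solutions $v_\pm$ of $\ddot v-\Delta v+v=0$ such that $\|(u-v_\pm,\dot u-\dot v_\pm)(t)\|_{H^1\times L^2}\to0$ as $t\to\pm\I$.
\end{enumerate}
\end{thm}

As usual, a strong solution is continuous in the energy space and has locally finite Strichartz norm; see Section \ref{cauchy}. The identification of the threshold with a ground state energy is a separate statement, \cite[Proposition 1.2]{IMN}, which we neither use nor reprove. Apart from textbook analysis, we quote only the Trudinger-Moser inequality \eqref{TM} and the linear estimates \eqref{Stz} and \eqref{disp}.

\subsection{Some notation}
We call (S) and (E) the \emph{non-critical} cases, and set $\ka_0=0$ in case (S). Let
\[
 (\HH,p)=(H^1,2_\star)\ \text{ in the non-critical cases},\qquad (\HH,p)=(\dot H^1,2^\star)\ \text{ in case (C)}.
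\]
In case (C) we study simultaneously all the equations
\begin{equation}\label{eq}
 \ddot u+\om^2u=f'(u),\qquad \om=\om_\mu=\sqrt{\mu^2-\Delta},
\end{equation}
with \emph{mass} $\mu\ge0$, replacing $u^2$ by $\mu^2u^2$ in $e$, $E$ and $J$. In the non-critical cases $\mu=1$ always. We put $\vec u=\om u-i\dot u$, so that the energy space becomes $L^2$ and
\begin{equation}\label{duh}
 \p_t(e^{-it\om}\vec u)=-ie^{-it\om}f'(u).
\end{equation}
The \emph{symmetry} with parameters $(t_0,x_0,h)$ sends $u$ to
\begin{equation}\label{sym}
 U(t,x)=h^{d/2-1}u(t_0+ht,x_0+hx),
\end{equation}
where $h>0$ in case (C) and $h=1$ otherwise. Then $U$ has mass $\mu h$, the same energy as $u$, and $\vec U(t,x)=h^{d/2}\vec u(t_0+ht,x_0+hx)$.

We write $g=\frac12(D-2)f$, $G(\fy)=\int g(\fy)dx$, $m=m_{1,0}$ and
\[
 K(\fy)=\|\om\fy\|_2^2-\int Df(\fy)\,dx=2J(\fy)-2G(\fy).
\]
Thus $K=K_{1,0}$ when $\mu=1$. By \eqref{hyp} we have $f\lec g$, $Df\ge\ga f$ and $Dg\ge\ga g$. Hence
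\begin{equation}\label{mono}
 s^{-\ga}F(s\fy)\text{ and }s^{-\ga}G(s\fy)\text{ are nondecreasing in }s>0.
\end{equation}
Let $V(z)=\max_{|y|\le|z|}|f''(y)|$. Fix a radially nonincreasing $\chi\in C_c^\I(\R^d)$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. For dyadic $N$, let $\Pi_N$ be the Fourier multiplier $\chi(\xi/N)$, and $\dot\Pi_N=\Pi_N-\Pi_{N/2}$. Appendix \ref{table} lists the notation introduced later.

\section{Variational estimates}
\subsection{Continuity of the functionals}
Call a set $B\subset\HH$ \emph{tame} if it is bounded and, when $d=2$, there is $N_0$ such that
\[
 \ka_0\sup_{\fy\in B}\|\na(1-\Pi_{N_0})\fy\|_2^2<4\pi .
\]
Small neighborhoods of compact sets are tame. Tameness is preserved by translations, by the operators $\Pi_N$, by taking the closed convex hull, and by adding a compact set. We use the Trudinger-Moser inequality in the form \cite{AT}
\begin{equation}\label{TM}
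 \|\na\fy\|_{L^2(\R^2)}^2\le a<4\pi\implies\int_{\R^2}(e^{\fy^2}-1)\,dx\le C_a\|\fy\|_2^2 .
\end{equation}

\begin{lem}\label{cont}
The maps $\fy\mapsto f(\fy),g(\fy)$ are continuous from $\HH$ to $L^1$. If $\{\fy_n\}$ is tame and $\fy_n\wto\fy$ in $\HH$, then $f'(\fy_n)\wto f'(\fy)$ in $\HH^*$, and
\[
 F(\fy_n)-F(\fy_n-\fy)\to F(\fy),\qquad G(\fy_n)-G(\fy_n-\fy)\to G(\fy).
\]
\end{lem}
\begin{proof}
On a tame set, $\fy V(\fy)$ is bounded in $L^2+L^{s'}$ for some $s\in[2,\I)$ with $\HH\subset L^s$, and the $L^2$ part is absent in case (C). For $d\ne2$ this is Sobolev's inequality. For $d=2$, $\Pi_{N_0}\fy$ is bounded, so $|\fy V(\fy)|^{s'}\lec\exp(\ka|(1-\Pi_{N_0})\fy|^2)$ whenever $\ka>s'\ka_0$. For large $s$ and suitable $\ka$, \eqref{TM} bounds the integral of this function over $\{|\fy|>1\}$.

Since $|f'(z)|+|g'(z)|\lec|z|V(z)$, the continuity follows by H\"older's inequality. By Rellich's theorem $\fy_n\to\fy$ locally in measure, so the same bound gives weak convergence of $f'(\fy_n)$ and $g'(\fy_n)$. Applying this to $\fy_n-\theta\fy$, we get
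\[
 F(\fy_n)-F(\fy_n-\fy)=\int_0^1\!\!\int f'(\fy_n-\theta\fy)\fy\,dx\,d\theta\to\int_0^1\!\!\int f'((1-\theta)\fy)\fy\,dx\,d\theta=F(\fy),
\]
and likewise for $G$.
\end{proof}

\subsection{Parameter independence}
In this subsection $\mu=1$.
\begin{lem}\label{indep}
Let $(\al,\be)$ satisfy \eqref{range}. Then $m_{\al,\be}=m$, and $K_{\al,\be}(\fy)$ has the sign of $K(\fy)$ whenever $J(\fy)<m$. In particular $\K^\pm_{\al,\be}=\K^\pm_{1,0}=:\K^\pm$.
\end{lem}
\begin{proof}
Put $a=2\al+(d-2)\be$ and $b=2\al+d\be$. Then $a,b,\al\ge0$, $a+b>0$, $\al+b>0$, and
\[
 K_{\al,\be}(\fy)=\tfrac a2\|\na\fy\|_2^2+\tfrac b2\|\fy\|_2^2-2\al G(\fy)-bF(\fy).
\]
Let $\fy\ne0$. Since $f'$ vanishes wherever $f$ does, $F(\fy)=0$ implies $G(\fy)=0$ and $K_{\al,\be}(\fy)>0$. By \eqref{mono},
\begin{equation}\label{ray}
 \begin{gathered}
 s^{-2}K_{\al,\be}(s\fy)\text{ is nonincreasing, positive for small }s>0,\\
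 \text{and negative for large $s$ if }F(\fy)>0.
 \end{gathered}
\end{equation}
Note also that $s\p_sJ(s\fy)=K(s\fy)$. If $K(\fy)=0$, it follows that $J(s\fy)\le J(\fy)$ for all $s>0$, while $K_{\al,\be}(s\fy)=0$ for some $s>0$. Hence $m_{\al,\be}\le m$.

Conversely, let $K_{\al,\be}(\fy)=0$. The number $\nu=\ga\al+d\be$ satisfies
\[
 \nu-b=(\ga-2)\al\ge0,\qquad \nu-a=(\ga-2_\star)\al+2b/d>0.
\]
By \eqref{mono}, $e^{-\nu\la}F(\fy^\la)$ and $e^{-\nu\la}G(\fy^\la)$ are nondecreasing in $\la$. So $e^{-\nu\la}\p_\la J(\fy^\la)=e^{-\nu\la}K_{\al,\be}(\fy^\la)$ is nonincreasing, and $J(\fy^\la)\le J(\fy)$ for all $\la$. On the other hand
\[
 K(\fy^\la)=e^{a\la}\|\na\fy\|_2^2+e^{b\la}\|\fy\|_2^2-2(F+G)(\fy^\la)
\]
is positive as $\la\to-\I$ and negative as $\la\to\I$. If $\al>0$, this holds because $\nu>\max(a,b)$. If $\al=0$, then $a<b$ and the last two terms equal $e^{b\la}[\|\fy\|_2^2-2(F+G)(\fy)]$; the bracket is negative because $K_{0,\be}(\fy)=0$ gives $\|\fy\|_2^2\le2F(\fy)$. Thus $K(\fy^\la)=0$ for some $\la$, and $m\le J(\fy^\la)\le J(\fy)$. Hence $m_{\al,\be}=m$.

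Finally let $J(\fy)<m$, so that $K(\fy)\ne0$. Then $J(s\fy)<m$ for all $s\in(0,1]$ if $K(\fy)>0$, and for all $s\ge1$ if $K(\fy)<0$. On that range $K_{\al,\be}(s\fy)$ cannot vanish, and \eqref{ray} determines its sign.
\end{proof}

\subsection{The potential well}
In case (C), let $C_*$ be the best constant in $\|\fy\|_{2^\star}\le C_*\|\na\fy\|_2$. If $K(\fy)=0$ and $\fy\neq0$, then $J(\fy)=\frac1d(\|\om\fy\|_2/\|\fy\|_{2^\star})^d$. By scaling, the threshold is therefore $m=C_*^{-d}/d$ for every mass $\mu\ge0$. We define $\K^\pm$ for every mass by $E<m$ and the sign of $K$. Sobolev's inequality takes the form
\begin{equation}\label{sob}
 dG(\fy)=\|\fy\|_{2^\star}^{2^\star}\le(G(\fy)/m)^{2/d}\|\na\fy\|_2^2 .
\end{equation}
In all cases we put, for $0\le E_0<m$,
\[
 \W(E_0)=\{\fy\mid J(\fy)\le E_0,\ G(\fy)<m\}.
\]

\begin{lem}\label{well}
The following hold, with constants independent of the mass.
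\begin{enumerate}
\item If $G(\fy)<m$, then $K(\fy)\ge0$, $G(\fy)\le J(\fy)$ and $\ga F(\fy)\le\|\om\fy\|_2^2$. Hence $\K^+=\{E<m,\ G<m\}$, and $E\sim\|\vec u\|_2^2$ on $\K^+$.
\item Along a continuous path in $\{J\le E_0\}$, the inequality $G<m$ holds everywhere or nowhere.
\item $\W(E_0)$ is tame, and there is $\de=\de(E_0)>0$ such that
\begin{equation}\label{coer}
 dG(\fy)+\de\|\fy\|_p^p\le\|\na\fy\|_2^2\qquad(\fy\in\W(E_0)).
\end{equation}
\item Every nonzero element of $\K^+$ satisfies $|P|<E$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $K(\fy)<0$, then $K(s\fy)=0$ for some $s\in(0,1)$, and $G(\fy)\ge G(s\fy)=J(s\fy)\ge m$. The rest follows from $K=2J-2G$ and $Df\ge\ga f$.

(2) By (1), $G$ takes no value in $(E_0,m)$ on the path.

(3) Boundedness follows from (1). In case (C), \eqref{coer} follows from \eqref{sob} and $G\le E_0$. Otherwise fix $s_0>1$ with $s_0^2E_0<m$. For $1\le s\le s_0$ we have $J(s\fy)\le s^2J(\fy)\le s_0^2E_0$. By (2) and Lemma \ref{indep}, $K_{d,-2}(s_0\fy)\ge0$, that is, $dG(s_0\fy)\le s_0^2\|\na\fy\|_2^2$. So $dG(\fy)\le s_0^{2-\ga}\|\na\fy\|_2^2$ by \eqref{mono}. Now \eqref{coer} follows from the Gagliardo-Nirenberg inequality $\|\fy\|_p^p\lec\|\fy\|_2^{4/d}\|\na\fy\|_2^2$.

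If $d=2$, then $K_{0,1}(\fy)=\|\fy\|_2^2-2F(\fy)\ge0$ gives $\|\na\fy\|_2^2\le2E_0$. For tameness it thus suffices to show $m\le2\pi/\ka_0$ when $\ka_0>0$. Let $\ka_0A^2>4\pi$, and take Moser's functions
\[
 \psi_n(x)=A(2\pi n)^{-1/2}\min\bigl(n,\log_+(1/|x|)\bigr).
\]
They satisfy $\|\na\psi_n\|_2=A$, $\|\psi_n\|_2\to0$ and $F(\psi_n)\ge\pi e^{-2n}f(A\sqrt{n/2\pi})\to\I$. So $K_{0,1}(s\psi_n)=0$ for some $n$ and $s\in(0,1)$, whence $m\le J(s\psi_n)\le A^2/2$.

(4) Let $(u_0,u_1)\in\K^+$. We may assume that $u_0\ne0$ and that $P$ is parallel to the $x_1$ axis. Put $B=J(u_0)-\frac12\|\p_1u_0\|_2^2$, so that $|P|\le E-B$. The function $u_0(x_1/\la,x_2,\dots,x_d)$ has
\[
 J=\tfrac1{2\la}\|\p_1u_0\|_2^2+\la B,\qquad G=\la G(u_0).
\]
If $B\le0$, then (1) and (2) give $\la G(u_0)\le E$ for all $\la\ge1$. Hence $G(u_0)=F(u_0)=0$, which makes $B$ positive. So $B>0$.
\end{proof}

\begin{lem}[Lower semicontinuity]\label{lsc}
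Let $\vec u_n$ be data in $\K^+$ with masses $\mu_n\to\mu$ and $\limsup E(u_n)\le E_0<m$. If $\vec u_n\wto\vec u$ in $L^2$, then $\vec u$ belongs to $\K^+$ for the mass $\mu$, and
\[
 E(u)+(\tfrac12-\tfrac1\ga)\limsup\|\vec u_n-\vec u\|_2^2\le E_0 .
\]
In particular $\W(E_0)$ is weakly closed.
\end{lem}
\begin{proof}
We have $u_n\wto u$ in $\HH$ and $\|u_n-u\|_\HH\le\|\vec u_n-\vec u\|_2+o(1)$; in case (C) this is because the contractions $|\na|\om_{\mu_n}^{-1}$ converge strongly on $L^2$. By Lemma \ref{cont},
\[
 G(u)+G(u_n-u)=G(u_n)+o(1)\le E_0+o(1).
\]
So $G(u)<m$, and $\ga F(u_n-u)\le\|u_n-u\|_\HH^2$ for large $n$ by Lemma \ref{well}(1), used with mass zero in case (C). It remains to insert this in
\[
 E(u_n)=E(u)+\tfrac12\|\vec u_n-\vec u\|_2^2-F(u_n-u)+o(1).\qedhere
\]
\end{proof}

\section{Blow-up}\label{blow}
The energy of a strong solution is conserved (Lemma \ref{ident} below), so $\K^+$ and $\K^-$ are invariant by Lemma \ref{well}(2). Suppose that a solution of \eqref{NLKG} in $\K^-$ exists for all $t\ge0$, and let $y=\|u\|_2^2$. Since $G(u)\ge m$,
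\[
 \ddot y=2\|\dot u\|_2^2-2K(u)\ge4(G(u)-J(u))\ge4(m-E)>0,
\]
so $y\to\I$. From $Df\ge\ga f$ we also get
\[
 \ddot y\ge(\ga+2)\|\dot u\|_2^2+(\ga-2)y-2\ga E .
\]
Thus $y\ddot y\ge\frac{\ga+2}4\dot y^2$ for large $t$. Then $y^{-(\ga-2)/4}$ is positive, eventually concave, and tends to $0$, which is impossible. Negative times are treated by time reversal. This proves part (1) of Theorem \ref{main}.

\section{Space-time norms}\label{cauchy}
\subsection{Linear estimates}
Let $r_0=\frac{2(d+2)}d$ and $r_1=\frac{2(d+1)}{d-1}$. We use the following Lebesgue spaces on $I\times\R^d$:
\[
 \begin{array}{l|c|c}
 &L&Z\\\hline
 d=1&L^{r_0}&L^{(d+2)/2}\\
 \text{non-critical, }d\ge2&L^{r_0}\cap L^{r_1}&L^{(d+2)/2}+L^{(d+1)/2}\\
 \text{critical}&L^{r_1}&L^{(d+1)/2}
 \end{array}
\]
If $L'$ is the dual of $L$, H\"older's inequality gives $\|aw\|_{L'}\lec\|a\|_Z\|w\|_L$. The Strichartz estimate \cite{St,Br,GV} states that for $t_0\in I$,
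\begin{equation}\label{Stz}
 \|\om^{-1}\vec u\|_{L}+\|\om^{-1/2}\vec u\|_{L^\I_tL^2_x}\lec\|\om^{-1/2}\vec u(t_0)\|_2+\|\ddot u+\om^2u\|_{L'} .
\end{equation}
The constant is independent of $I$ and, by scaling, of $\mu$.

Let $\mathcal D$ be the set of functions with Fourier transform in $C_c^\I(\R^d\setminus\{0\})$. For $\zeta\in\mathcal D$, stationary phase \cite[Chapter VIII]{Stein} gives $\|e^{it\om}\zeta\|_\I\lec\langle t\rangle^{-d/2}$ if $\mu=1$, and $\|e^{it\om}\zeta\|_\I\lec\langle t\rangle^{-(d-1)/2}$ uniformly for bounded $\mu$. Interpolating with $L^2$, we have for each exponent $r_j$ occurring in $L$, uniformly for bounded $\mu$,
\begin{equation}\label{disp}
 \|e^{it\om}\zeta\|_{r_j}^{r_j}\le C_\zeta\langle t\rangle^{-2}.
\end{equation}

To reach the energy space we add half a derivative. With $\de_yw=w(\cdot+y)-w$, put
\[
 \|w\|_X^2=\mu\|w\|_L^2+\int_{\R^d}\|\de_yw\|_L^2\frac{dy}{|y|^{d+1}},
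\]
and define $X'$ in the same way from $L'$. The same expression built on $L^2_x$ is comparable to $\|\om^{1/2}w\|_2^2$. Hence \eqref{Stz}, applied to $\sqrt\mu\,u$ and $\de_yu$, yields
\begin{equation}\label{StzX}
 \|u\|_X+\|\vec u\|_{L^\I_tL^2_x}\lec\|\vec u(t_0)\|_2+\|\ddot u+\om^2u\|_{X'} .
\end{equation}
The kernels $k_N$ of $\dot\Pi_N$ have mean zero and satisfy $\sum_NN|k_N(y)|\lec|y|^{-d-1}$. Therefore
\begin{equation}\label{LP}
 \sum_NN\|\dot\Pi_Nw\|_L^2\lec\|w\|_X^2,\qquad\sum_NN\|\dot\Pi_Nw\|_{L'}^2\lec\|w\|_{X'}^2 .
\end{equation}

\subsection{Nonlinear estimates}
We measure solutions by $S(u;I)=\iint_{I\times\R^d}\sigma(u)\,dx\,dt$, where
\[
 \begin{array}{llll}
 \sigma(u)=\min(|u|,1)^q,&q=p_1(d+2)/2,&r=r_0&\text{(non-critical)},\\[2pt]
 \sigma(u)=|u|^q,&q=2(d+1)/(d-2),&r=r_1&\text{(critical)}.
 \end{array}
\]
Note that $q>r$, and that $S$ is invariant under \eqref{sym}. Define
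\[
 \Gamma=|\Pi_1u|+\sup_{N\ge2}N^{1/2}|\dot\Pi_Nu|\quad\text{(non-critical)},\qquad \Gamma=\sup_{N\in2^{\mathbb Z}}N^{1/2}|\dot\Pi_Nu|\quad\text{(critical)}.
\]
By \eqref{LP}, $\|\Gamma\|_L\lec\|u\|_X$.

\begin{lem}\label{point}
Let $u\in X$ take its values in a tame set. With constants depending only on that set, the following hold.
\begin{enumerate}
\item $S(u)\lec\|u\|_X^r$, and $\|V(u)\|_Z\lec S(u)^c(1+\|u\|_X)^C$ for some $c,C>0$.
\item For each $\e>0$ there are $M$ and $C_\e$ such that, at almost every point where $\sigma(u)>\e\Gamma^r$, there is a dyadic $h$, equal to $1$ in the non-critical cases, with
\begin{equation}\label{conc}
 h^{d/2-1}|u(t,x)|\le C_\e,\qquad h^{d/2-1}|\Pi_{M/h}u(t,x)|\ge1/C_\e .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Summing over the frequencies above $N$ (with $N\ge1$ in the non-critical cases), we have almost everywhere
\begin{equation}\label{high}
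 |u-\Pi_Nu|\lec N^{-1/2}\Gamma .
\end{equation}
The Cauchy-Schwarz inequality in frequency gives
\begin{equation}\label{low}
 |\Pi_Nu|\le\begin{cases}CN^{d/2-1}&(d\ge3),\\ C+\|\na(1-\Pi_{N_0})u\|_2\sqrt{(\log N)/2\pi}&(d=2).\end{cases}
\end{equation}

\emph{Critical case.} Choose $h^{-1}=N\sim\Gamma^{2/(d-1)}$. Then $|u|\lec h^{1-d/2}\sim\Gamma^{r/q}$. This gives (1), because $V(u)^{(d+1)/2}\sim\sigma(u)$. If $\sigma(u)>\e\Gamma^r$, then $|u|\gtrsim\e^{1/q}h^{1-d/2}$, while $|u-\Pi_{M/h}u|\lec M^{-1/2}h^{1-d/2}$ by \eqref{high}. This gives (2) for large $M$.

\emph{Non-critical cases.} Here $|u|\lec\Gamma$, so $\sigma(u)\le|u|^r\lec\Gamma^r$. If $\sigma(u)>\e\Gamma^r$, then $\e^{1/(q-r)}\lec|u|\lec\Gamma\le\e^{-1/r}$, and (2) follows from \eqref{high}.

We have $V(u)^{(d+2)/2}\lec\sigma(u)$ where $|u|\le1$, and everywhere if $d=1$. Let $d\ge2$. The set $\{|u|>1\}$ has measure at most $S(u)$, and $\Gamma\gtrsim1$ on it. Choosing $N\sim\Gamma^{2/(d-1)}$ in \eqref{high} and \eqref{low}, we find on this set
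\[
 V(u)\lec\Gamma^{4\theta/(d-1)}\quad\text{for some }\theta\in(0,1).
\]
Indeed, for $d\ge3$ we may take $\theta=p_2(d-2)/4$. For $d=2$ we use $V(u)\lec e^{\ka u^2}$ with $\ka$ slightly above $\ka_0$, and any $\theta$ with $4\pi\theta>\ka_0\sup\|\na(1-\Pi_{N_0})u\|_2^2$ will do. By H\"older's inequality,
\[
 \iint_{|u|>1}V(u)^{(d+1)/2}\lec\iint_{|u|>1}\Gamma^{\theta r_1}\lec S(u)^{1-\theta}\|u\|_X^{\theta r_1}.\qedhere
\]
\end{proof}

The mean value theorem gives
\begin{equation}\label{lip}
 \|f'(u)-f'(w)\|_{L'}\lec\bigl(\|V(u)\|_Z+\|V(w)\|_Z\bigr)\|u-w\|_L .
\end{equation}
Taking $w=0$ and $w=u(\cdot+y)$, we obtain
\begin{equation}\label{nl}
 \|f'(u)\|_{X'}\lec\|V(u)\|_Z\|u\|_X .
\end{equation}

\subsection{The Cauchy problem}
A \emph{(strong) solution} on $I$ is a distributional solution of \eqref{eq} with $\vec u\in C(I;L^2)$ which belongs to $X$ on compact subintervals.

\begin{lem}\label{lwp}
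\begin{enumerate}
\item Each $\vec u(0)\in L^2$ generates a unique maximal solution, on an open interval $I(u)$. For fixed mass, the existence time is locally uniform in the data, and $\vec u$ depends continuously on the data, uniformly on compact subintervals of $I(u)$. Two solutions whose data agree on a ball agree in its domain of dependence.
\item If a solution takes values in a tame set on $I$, with $\|\vec u\|_{L^\I_tL^2_x}+S(u;I)\le A$, then $\|u\|_X+\|f'(u)\|_{X'}\le C$ on $I$, where $C$ depends only on $A$ and the tame set.
\item A solution in $\K^+$ with $S(u;I(u))<\I$ is global and scatters. There is $\eta>0$, independent of the mass, such that $S(u;I(u))\lec E(u)$ for solutions in $\K^+$ with $E(u)\le\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $u^0$ be the free solution. For small $\rho>0$, choose a neighborhood $I\subset[-1,1]$ of $0$ on which $\|u^0\|_X<\rho$. Consider the functions with
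\[
 \|u-u^0\|_X+\|\om(u-u^0)\|_{L^\I_tL^2_x}\le\rho .
\]
They take values in a tame set independent of $\rho$, so $\|V(u)\|_Z\lec\rho^{cr}$. By \eqref{StzX} and \eqref{nl}, the Duhamel map preserves this class. By \eqref{Stz} and \eqref{lip}, it contracts distances in $L$. The first Picard step has finite length because $f'(u)\in L'$. For $\mu>0$ this is part of \eqref{nl}; for $\mu=0$ it holds because $2^\star\le(2^\star-1)r_1'\le q$ and $I$ is bounded. The iterates therefore converge, and the limit stays in the class by Fatou's lemma. The same $I$ works for nearby data.

By \eqref{duh}, \eqref{StzX} and dominated convergence,
\begin{equation}\label{limit}
 f'(u)\in X'\text{ on }(a,b)\implies e^{-it\om}\vec u(t)\in C([a,b];L^2),
\end{equation}
including when $a$ or $b$ is infinite. So the limit is a strong solution. Uniqueness follows from \eqref{Stz} and \eqref{lip} on short intervals. The same argument, with $f'(u)-f'(w)$ multiplied by the indicator function of a cone, gives the domain of dependence property.

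If $\vec u_n(0)\to\vec u(0)$, then $u_n\to u$ locally in measure on $I\times\R^d$, by Rellich's theorem and uniqueness. Write $\de_yf'(u_n)=a_n\de_yu_n$ with $a_n=\int_0^1f''(u_n+\theta\de_yu_n)d\theta$, and similarly for $u$. Then
\[
 \de_y(f'(u_n)-f'(u))=a_n\de_y(u_n-u)+(a_n-a)\de_yu .
\]
Since $a_n-a$ is bounded in $Z$ and tends to $0$ locally in measure, the last term tends to $0$ in $L'$ for almost every $y$, with norm $O(\|\de_yu\|_L)$. Hence $\|f'(u_n)-f'(u)\|_{X'}\lec\rho^{cr}\|u_n-u\|_X+o(1)$. Now \eqref{StzX} gives continuous dependence on $I$, and we iterate.

(2) Split $I$ into a bounded number of intervals on which $S\le\e$. On each of them
\[
 \|u\|_X\lec A+\e^c(1+\|u\|_X)^{C}\|u\|_X ,
\]
and a continuity argument applies for small $\e$.

(3) By (2) and \eqref{limit}, $e^{-it\om}\vec u(t)$ converges at both ends of $I(u)$. By (1) these ends are infinite, so $u$ scatters. For small energy, the continuity argument applied to $\|u\|_X\lec E^{1/2}+\|u\|_X^{1+cr}(1+\|u\|_X)^C$ gives $S\lec\|u\|_X^r\lec E$.
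\end{proof}

Part (3) used the invariance of $\K^+$. This rests on the next lemma, whose proof does not use (3).

\begin{lem}\label{ident}
Let $u$ be a solution on a compact interval $I$. Put $u^N=\Pi_Nu$ and $R^N=\ddot u^N+\om^2u^N-f'(u^N)$. Then $R^N\to0$ in $L'$ and $R^N\na_{t,x}u^N\to0$ in $L^1(I\times\R^d)$ as $N\to\I$.

Consequently $E$ and $P$ are conserved, and the identities obtained by multiplying \eqref{eq} by $a\dot u+b\cdot\na u+cu$, with smooth coefficients, hold in the sense of distributions.
\end{lem}
\begin{proof}
We have $R^N=(\Pi_N-1)f'(u)+f'(u)-f'(u^N)$. So $\|R^N\|_{L'}=o(N^{-1/2})$ by \eqref{LP}, \eqref{lip} and \eqref{nl}. By \eqref{LP} again, $\|\na u^N\|_L+\|\om\Pi_Nf'(u)\|_{L'}=O(N^{1/2})$. Then \eqref{Stz}, applied to $\om u^N$, gives $\|\dot u^N\|_L=O(N^{1/2})$. This proves the first assertion. The identities hold for $u^N$ with an error $R^N(a\dot u^N+b\cdot\na u^N+cu^N)$, and we pass to the limit using Lemma \ref{cont}.
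\end{proof}

From now on solutions are maximal, and $S(u;I)$ stands for $S(u;I\cap I(u))$. We write $S^+(u)=S(u;[0,\I))$ and $S^-(u)=S(u;(-\I,0])$.

\section{Weak limits}
In this section $u_n$ are solutions in $\K^+$, with masses $\mu_n$, $0\in I(u_n)$ and $E(u_n)\le E_0<m$. We pass to subsequences freely.

\subsection{Frames and bubbles}
A \emph{frame} is a sequence of symmetries $(t_n,x_n,h_n)$ such that $0\le t_n\in I(u_n)$, and both $S(u_n;[0,t_n])$ and $\mu_nh_n$ are bounded. Let $U_n$ be the transform \eqref{sym} of $u_n$, and put $\om_n=\om_{\mu_nh_n}$ and $a_n=-t_n/h_n$. Along a subsequence,
\[
 \mu_nh_n\to\mu,\qquad a_n\to a\in[-\I,0],\qquad\vec U_n(0)\wto\vec U(0).
\]
The solution $U$ with mass $\mu$ and data $\vec U(0)$ is the \emph{bubble} of the frame. It lies in $\K^+$ by Lemma \ref{lsc}.

\begin{lem}\label{bubble}
Suppose that $0\le b_n\in I(U_n)$, $b_n\to b\in[0,\I]$, and $S(U_n;[a_n,b_n])$ is bounded. Then $[a,b]\cap\R\subset I(U)$, $S(U;[a,b])<\I$, and $U_n\to U$ in $L^2_{\rm loc}((a,b)\times\R^d)$. Moreover $z(t)=e^{-it\om}\vec U(t)$ extends continuously to $[a,b]$, and
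\begin{equation}\label{wl}
 e^{-is_n\om_n}\vec U_n(s_n)\wto z(s)\quad\text{whenever }[a_n,b_n]\ni s_n\to s\in[-\I,\I].
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lwp}(2), $U_n$ is bounded in $X$ and $f'(U_n)$ in $X'$ on $[a_n,b_n]$. Let $z_n(t)=e^{-it\om_n}\vec U_n(t)$, extended by constants outside this interval. For $\zeta\in\mathcal D$ and $s<t$, \eqref{duh} and \eqref{LP} give
\[
 |\langle z_n(t)-z_n(s),\zeta\rangle|\le C_\zeta\|e^{i\tau\om_n}\zeta\|_{L((s,t)\times\R^d)} .
\]
By \eqref{disp}, the functions $\langle z_n,\zeta\rangle$ are equicontinuous on the compact interval $[-\I,\I]$. So a subsequence of $z_n$ converges weakly in $L^2$, uniformly on $[-\I,\I]$, to some $z$.

Let $\tilde U(t)=\om^{-1}\operatorname{Re}(e^{it\om}z(t))$. For $a<t<b$ we have $U_n(t)\wto\tilde U(t)$ in $\HH$, hence strongly in $L^2_{\rm loc}$. By Lemma \ref{cont} we may pass to the limit in \eqref{duh}. The values of $\tilde U$ form a tame set, and $\tilde U\in X$ on $(a,b)$ by Fatou's lemma. So $S(\tilde U;(a,b))<\I$ and $f'(\tilde U)\in X'$. By \eqref{limit}, $z$ is strongly continuous on $[a,b]$, and $\tilde U=U$ by uniqueness. Since the limit is determined, the whole sequence converges.
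\end{proof}

The lemma always applies with $b_n=0$. We call $\psi=z(a)$ the \emph{incoming wave} of the frame. Since $F\ge0$, we have $2E(U)\le\|z(t)\|_2^2$ for all $t$, so $2E(U)\le\|\psi\|_2^2$. Two frames are \emph{orthogonal} if
\begin{equation}\label{dist}
 \Bigl|\log\frac{h_n}{h_n'}\Bigr|+\frac{|t_n-t_n'|+|x_n-x_n'|}{h_n+h_n'}
\end{equation}
tends to infinity.

\begin{lem}\label{bessel}
For any finite family of pairwise orthogonal frames,
\[
 2\sum_jE(U^j)\le\sum_j\|\psi^j\|_2^2\le\limsup\|\vec u_n(0)\|_2^2 .
\]
\end{lem}
\begin{proof}
Associate with each frame the unitary operators $\T_n\fy=h_n^{d/2}(e^{it_n\om_{\mu_n}}\fy)(x_n+h_n\,\cdot)$. By \eqref{wl},
\[
 \T_n\vec u_n(0)=e^{-ia_n\om_n}\vec U_n(a_n)\wto\psi .
\]
For orthogonal frames and $\zeta,\zeta'\in\mathcal D$ we have $\langle\T_n^*\zeta,\T_n'^*\zeta'\rangle\to0$. Indeed, if $|\log(h_n/h_n')|\to\I$, the Fourier supports become disjoint. If the scales are comparable and $|t_n-t_n'|/h_n\to\I$, we use \eqref{disp}. Otherwise we pair functions from two compact subsets of $L^2$, translated far apart. By density, the vectors $(\T_n^j)^*\psi^j$ are asymptotically orthogonal. Expanding $\|\vec u_n(0)-\sum_j(\T_n^j)^*\psi^j\|_2^2\ge0$ finishes the proof.
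\end{proof}

\subsection{A non-scattering bubble}
\begin{prop}\label{inherit}
If $S^+(u_n)\to\I$ (infinite values being allowed), then along a subsequence there is a frame whose bubble satisfies $S^+(U)=\I$.
\end{prop}
\begin{proof}
Suppose not. Then by Lemma \ref{bubble}, every bubble along every subsequence has $S(U;[a,\I))<\I$.

\emph{Step 1. A bound for all bubbles together.} Let $\eta$ be as in Lemma \ref{lwp}(3). Select pairwise orthogonal frames with $E(U^j)>\eta$, one after another, for as long as this is possible along a subsequence. By Lemma \ref{bessel} the process stops after $k\ge0$ steps. In any finite orthogonal family containing these $k$ frames, the other bubbles have energy at most $\eta$, and so satisfy $S(U^j;\R)\lec E(U^j)$. By Lemma \ref{bessel} again, there is $A_0<\I$ such that every such family obeys
\begin{equation}\label{A0}
 \sum_jS(U^j;[a^j,\I))\le A_0 .
\end{equation}

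\emph{Step 2. Stopping the solutions.} Fix $A\ge A_0+2$ larger than all $S(u_n;[0,t_n^j])$ with $j\le k$. For large $n$ choose $T_n\in I(u_n)$ with $S(u_n;[0,T_n])=A$. By Lemma \ref{lwp}(2), the functions $\Gamma_n$ associated with $u_n$ are bounded in $L^r([0,T_n]\times\R^d)$. Fix $\e>0$ such that $\e\iint\Gamma_n^r\le1$, and let $\Omega_n\subset[0,T_n]\times\R^d$ be the set where $\sigma(u_n)>\e\Gamma_n^r$. Then
\begin{equation}\label{A1}
 \iint_{\Omega_n}\sigma(u_n)\,dx\,dt\ge A_0+1 .
\end{equation}

\emph{Step 3. Covering $\Omega_n$.} After removing a null set, every $(t,x)\in\Omega_n$ carries a scale $h$ satisfying \eqref{conc}. Any sequence of such triples $(t_n,x_n,h_n)$ is a frame. Indeed $t_n\le T_n$, and $\mu_nh_n$ is bounded, because for $\mu_n>0$ Bernstein's inequality gives
\[
 1/C_\e\le|\Pi_MU_n(0,0)|\lec M^{d/2}\|U_n(0)\|_2\lec M^{d/2}/(\mu_nh_n).
\]
The bubble of this frame has $|\Pi_MU(0,0)|\ge1/C_\e$, so its energy is at least some $c_\e>0$.

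Add frames of this kind to our family for as long as orthogonality can be kept along a subsequence. By Lemma \ref{bessel} this process also stops. Then there is $R$ such that, for large $n$, every triple $(t,x,h)$ from $\Omega_n$ is within distance $R$, in the sense of \eqref{dist}, of one of the chosen frames; otherwise one more could be added. In the coordinates of that frame the point lies in a fixed ball $B\subset\R^{1+d}$, and $\sigma(U_n^j)\le C$ at the point, by the first inequality in \eqref{conc}. With $b_n^j=(T_n-t_n^j)/h_n^j$ we obtain
\[
 \iint_{\Omega_n}\sigma(u_n)\le\sum_j\iint_{B\cap\{a_n^j<t<b_n^j\}}\min(\sigma(U_n^j),C).
\]
By Lemma \ref{bubble} and bounded convergence, the right side tends along a subsequence to a limit which is at most $\sum_jS(U^j;[a^j,\I))$. This contradicts \eqref{A0} and \eqref{A1}.
\end{proof}

\section{Construction of a critical element}
By Lemma \ref{lwp}(3), it remains to prove that $S(u;\R)<\I$ for all solutions in $\K^+$. Assume that this fails for some admissible mass, and let
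\[
 E^\star=\inf\{E(u)\mid u\text{ is a solution in $\K^+$ of any admissible mass},\ S(u;\R)=\I\}.
\]
Then $\eta\le E^\star<m$. A \emph{critical element} is a solution in $\K^+$, defined at $t=0$, with $E(u)=E^\star$ and $S^+(u)=S^-(u)=\I$.

\begin{prop}\label{PS}
Let $u_n$ be solutions in $\K^+$ with $E(u_n)\to E^\star$ and $S^\pm(u_n)\to\I$. Along a subsequence there are symmetries $(0,x_n,h_n)$ such that $\mu_nh_n$ converges to the mass of a critical element, and $h_n^{d/2}\vec u_n(0,x_n+h_n\,\cdot)$ converges strongly in $L^2$ to its data.
\end{prop}
\begin{proof}
Proposition \ref{inherit} gives a frame with $S^+(U)=\I$. Then $E(U)\ge E^\star$, so $\vec U_n(0)\to\vec U(0)$ strongly and $E(U)=E^\star$, by Lemma \ref{lsc}.

Since $S^-(U_n)\ge S^-(u_n)\to\I$, we may apply Proposition \ref{inherit} to the sequence $U_n(-t)$. We get a frame whose bubble $U'$ has $S^+(U')=\I$, and in particular positive energy. For this sequence the constant frame $(0,0,1)$ has the bubble $U(-t)$. By the strong convergence, its incoming wave alone gives equality in the second inequality of Lemma \ref{bessel}. So the frame of $U'$ is not orthogonal to it, and its parameters converge along a subsequence. By \eqref{wl} for the constant frame, $U'$ is the image of $U(-t)$ under a symmetry. Thus $S^-(U)=\I$.

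As $S(U;[a,0])<\I$, it follows that $a$ is finite. By \eqref{wl},
\[
 h_n^{d/2}\vec u_n(0,x_n+h_n\,\cdot)=\vec U_n(a_n)\wto\vec U(a).
\]
The convergence is strong by Lemma \ref{lsc}, and $U(a+\cdot)$ is a critical element.
\end{proof}

Critical elements exist. To see this, take a minimizing sequence for $E^\star$. After time reversal $S^+(u_n)=\I$, and after a time translation also $S^-(u_n)\ge n$, so the proposition applies.

For a critical element $u$, let
\[
 \ee=\dot u^2+|\na u|^2+\mu^2u^2+g(u)+|u|^p .
\]
This density dominates a multiple of $|e(u)|$, and it depends continuously in $L^1$ on $(\mu,\vec u(t))$. The function
\[
 h\mapsto\max_{y\in\R^d}\int e^{-|x-y|/h}\ee(t,x)\,dx
\]
increases strictly and continuously from $0$ to $\int\ee\,dx\ge2E^\star$. Let $h(t)$ be the point where it equals $E^\star$, and let $c(t)$ be a maximizing $y$. These quantities transform naturally under \eqref{sym}. When the densities converge in $L^1$, the scales converge and the centers stay bounded. In the non-critical cases we keep $c(t)$ and reset $h(t)=1$. Applying Proposition \ref{PS} to $u(t_n+\cdot)$ for arbitrary $t_n\in I(u)$, we obtain the following.

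\begin{cor}\label{compact}
For a critical element $u$, the set
\[
 \bigl\{\bigl(\mu h(t),\ h(t)^{d/2}\vec u(t,c(t)+h(t)\,\cdot)\bigr)\bigm| t\in I(u)\bigr\}
\]
is precompact in $[0,\I)\times L^2$. Every point of its closure consists of the mass and the data of a critical element.
\end{cor}

\section{Exclusion of the critical element}
\subsection{The potential well on spacelike graphs}
\begin{lem}\label{graph}
Let $u$ be any solution in $\K^+$, and $I\subset I(u)$ a compact interval. There is a null set $\mathcal N\subset I\times\R^d$, whose sections at the two ends of $I$ are null in $\R^d$, with the following property. Let $\phi:\R^d\to I$ be $1$-Lipschitz, with $(\phi(x),x)\notin\mathcal N$ for almost every $x$. Then $w(x)=u(\phi(x),x)$ satisfies
\[
 w\in\W(E(u)),\qquad \na w(x)=(\na u+\dot u\na\phi)(\phi(x),x).
\]
\end{lem}
\begin{proof}
Fix $t_0\in I$. With $u^N$ and $R^N$ as in Lemma \ref{ident}, let $w^N(x)=u^N(\phi(x),x)$. Integrate the identity $\p_te(u^N)-\na\cdot(\dot u^N\na u^N)=R^N\dot u^N$ between $t=t_0$ and the graph of $\phi$. On the graph the flux density is
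\[
 e(u^N)+\dot u^N\na\phi\cdot\na u^N=\frac{|\na w^N|^2+\mu^2|w^N|^2}2-f(w^N)+\frac{1-|\na\phi|^2}2|\dot u^N|^2 .
\]
Hence, uniformly for all $1$-Lipschitz $\phi:\R^d\to I$,
\[
 J(w^N)\le E(u^N(t_0))+\|R^N\dot u^N\|_{L^1}=E(u)+o(1).
\]
Now deform $\phi$ to a constant through $t_0+\theta(\phi-t_0)$, $0\le\theta\le1$. By the fundamental theorem of calculus in $t$, the functions $\sup_{t\in I}|u^N(t)-u^N(t_0)|$ and $\sup_{t\in I}|\na_{t,x}u^N(t)|$ belong to $L^2_x$. So by dominated convergence the traces form a continuous path in $u^N(t_0)+H^1$. For large $N$ we have $G(u^N(t_0))<m$, and Lemma \ref{well}(2) gives $w^N\in\W(E(u)+o(1))$.

Along a subsequence, $u^N$ and $\na_{t,x}u^N$ converge pointwise outside a set $\mathcal N$ as in the statement. Then $w^N$ and $\na w^N$ converge almost everywhere, hence weakly, and Lemma \ref{lsc} concludes the proof.
\end{proof}

By Fubini's theorem, the lemma applies to almost every member of the families of truncated planes and hyperboloids used below.

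\subsection{Tilted planes and the virial identity}
\begin{prop}\label{soliton}
No critical element exists for all $t\ge0$ with $h(t)$ bounded on $[0,\I)$.
\end{prop}
\begin{proof}
Let $u$ be such a solution, and write $E=E^\star$. By Corollary \ref{compact},
\begin{equation}\label{tight}
 \sup_{t\ge0}\int_{|x-c(t)|>R}\ee\,dx\to0\qquad(R\to\I).
\end{equation}
Let $v=P/E$, so that $|v|<1$ by Lemma \ref{well}(4). Below, $o(\cdot)$ refers to $T\to\I$ and is uniform in $t\in[0,T]$.

\emph{Step 1. The solution travels with velocity $v$.} With $\zeta(x)=e^{-|x|^2}$, the energy identity gives
\[
 \frac d{dt}\int\zeta\Bigl(\frac{x-vt}T\Bigr)e(u)\,dx=-\frac1T\int(\na\zeta)\Bigl(\frac{x-vt}T\Bigr)\cdot\bigl(\dot u\na u+ve(u)\bigr)dx .
\]
By \eqref{tight}, replacing $x$ by $c(t)$ in the weights changes both integrals by $o(1)$. Since $\int(\dot u\na u+ve(u))dx=0$, the right side is $o(1/T)$. Hence $E\zeta((c(t)-vt)/T)=E+o(1)$, that is, $c(t)-vt=o(T)$. So $R=\sqrt T+\sup_{0\le t\le T}|c(t)-vt|$ satisfies
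\begin{equation}\label{tube}
 R=o(T),\qquad\int_{|x-vt|>R}\ee\,dx=o(1).
\end{equation}

\emph{Step 2. Virial identities.} Let $\chi_R=\chi((x-vt)/R)$ and
\[
 M_0=\int\chi_Ru\dot u\,dx,\qquad M_1=\int\chi_R\dot u\bigl[(x-vt)\cdot\na u+\tfrac d2u\bigr]dx .
\]
H\"older's inequality gives $\|u\|_{L^2(B)}\lec R\|u\|_{L^p(B)}$ for $B\subset\{|x-vt|\le2R\}$. So $M_0,M_1=O(R)$, and by \eqref{tube} all errors due to the cut-off are $o(1)$ in
\begin{align}
 \dot M_0&=\|\dot u\|_2^2-K(u)+o(1),\label{M0}\\
 \dot M_1&=-\|\na u\|_2^2+dG(u)+v\cdot P+o(1).\notag
\end{align}
Using $2E=\|\dot u\|_2^2+K(u)+2G(u)$ and $v\cdot P=|v|^2E$, we find
\[
 \dot M_1-\tfrac{|v|^2}2\dot M_0=-\|\na u+v\dot u\|_2^2+(d-|v|^2)G(u)+o(1).
\]
Therefore
\begin{equation}\label{upper}
 \int_0^T\!\!\int\bigl[|\na u+v\dot u|^2-d\,g(u)\bigr]dx\,dt\le o(T).
\end{equation}

\emph{Step 3. Coercivity.} Let $\Theta=|\na u+v\dot u|^2-d\,g(u)-\de|u|^p$, with $\de$ from \eqref{coer}. For $s$ in the interval $\Sigma=(R,(1-|v|^2)T-R)$, let
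\[
 \phi_s(x)=\max\bigl(0,\min(T,s+v\cdot x)\bigr).
\]
The flat parts of this graph, at $t=0$ and $t=T$, lie in $|x-vt|>R$. So Lemma \ref{graph}, \eqref{coer} and \eqref{tube} give, uniformly for almost every $s\in\Sigma$,
\[
 \int_{0<s+v\cdot x<T}\Theta(s+v\cdot x,x)\,dx\ge-o(1).
\]
Integration in $s$ covers the part of $[0,T]\times\R^d$ where $t-v\cdot x\in\Sigma$. Since $t-v\cdot x=(1-|v|^2)t-v\cdot(x-vt)$, at any other point either $|x-vt|>R$, or $t$ is within $2R/(1-|v|^2)$ of $0$ or $T$. By \eqref{tube}, these points contribute $o(T)$. Thus $\int_0^T\!\int\Theta\ge-o(T)$, and comparison with \eqref{upper} yields
\begin{equation}\label{evac}
 \int_0^T\|u\|_p^p\,dt=o(T).
\end{equation}

\emph{Step 4. Contradiction.} By Corollary \ref{compact}, $\|u(t_n)\|_p\to0$ implies $\|\om u(t_n)\|_2\to0$. So \eqref{evac} gives $\int_0^T\|\om u\|_2^2\,dt=o(T)$. Integrating \eqref{M0}, we get $\int_0^T\|\dot u\|_2^2\,dt=o(T)$ as well. Hence $ET=o(T)$, which is absurd.
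\end{proof}

\subsection{Hyperboloids and the conformal identity}
This subsection concerns only case (C).
\begin{prop}\label{cone}
Every critical element with $\mu=0$ is global.
\end{prop}
\begin{proof}
Suppose not. After a time reversal and a time translation, $I(u)=(0,T_+)$ with $T_+\le\I$.

\emph{Step 1. Support in a cone.} Let $t_n\downarrow0$ and $\rho_n=\sqrt{t_n}$. By Corollary \ref{compact} and the local uniformity of the existence time, $h(t_n)\lec t_n=o(\rho_n)$. By the same corollary, the data $[1-\chi((x-c(t_n))/\rho_n)](u,\dot u)(t_n)$ tend to $0$ in $\dot H^1\times L^2$. For large $n$ they generate global solutions in $\K^+$, whose energies tend to $0$ and which agree with $u$ for $|x-c(t_n)|>2\rho_n+|t-t_n|$. Hence, for each $t\in I(u)$,
\[
 \int_{|x-c(t_n)|>2\rho_n+t}\ee(t,x)\,dx\to0 .
\]
Since $u\ne0$, the sequence $c(t_n)$ is bounded. Translating one of its limit points to the origin, we see that $u$ is supported in $|x|\le t$.

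Put $s=t^2-|x|^2$. If $T_+=\I$, let $\la_0=1$. If $T_+<\I$, then in the same way $u$ is supported in a cone $|x-x_+|\le T_+-t$, and $|x_+|<T_+$ because $u\ne0$. In that case fix $0<\la_0<T_+^2-|x_+|^2$. Within the region $\{s<\la_0\}$, $u$ vanishes for $t$ near $T_+$, and we continue it by zero. In both cases $u$ now solves the equation in $\{t>0,\ s<\la_0\}$.

\emph{Step 2. Traces.} For $0<s<\la_0$ let $w_s(x)=u(\sqrt{s+|x|^2},x)$. Apply Lemma \ref{graph} to $\min(T,\sqrt{s+|x|^2})$, and let $T\uparrow T_+$ along a sequence. The traces eventually agree with $w_s$ on each ball. Since $\W(E^\star)$ is weakly closed, $w_s\in\W(E^\star)$ and $\na w_s=\na u+\frac xt\dot u$ for almost every $s$. Here $\|w_s\|_p^p=dG(w_s)$ and $F=\frac{d-2}2G$, so \eqref{coer} gives
\begin{equation}\label{gap}
 (1+\de)G(w_s)\le J(w_s)\le E^\star .
\end{equation}

\emph{Step 3. The conformal identity.} Multiplying the equation by
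\[
 \mathcal Mu=(t^2+|x|^2)\dot u+2t\,x\cdot\na u+(d-1)tu,
\]
we obtain $\p_tQ^0+\na\cdot Q=t[(d-1)Df(u)-2(d+1)f(u)]=2t\,g(u)$, where
\begin{align*}
 Q^0&=\tfrac12\bigl(t\dot u+x\cdot\na u+(d-1)u\bigr)^2+\tfrac12|t\na u+x\dot u|^2\\
 &\qquad+\tfrac12\bigl(|x|^2|\na u|^2-(x\cdot\na u)^2\bigr)-(t^2+|x|^2)f(u),\\
 Q&=-(\mathcal Mu)\na u-tx\bigl(\dot u^2-|\na u|^2+2f(u)\bigr)-(d-1)xu\dot u .
\end{align*}
Expanding the squares shows that the flux through the hyperboloids is
\[
 Q^0-\frac xt\cdot Q=\frac{(\mathcal Mu)^2}{2t^2}+s\Bigl[\frac12\Bigl|\na u+\frac xt\dot u\Bigr|^2-f(u)\Bigr].
\]
Fix $0<\la<\la_0$, and test the identity against $(\la-s)_+$ on $0<t<T$. There is no contribution from $t=0$, since $\int|Q^0|dx\lec t^2$ by the support property and Sobolev's inequality. Dropping nonnegative terms, we get
\begin{multline*}
 \iint_{t<T,\ s<\la}\Bigl\{s\Bigl[\frac12\Bigl|\na u+\frac xt\dot u\Bigr|^2-f(u)\Bigr]-(\la-s)g(u)\Bigr\}2t\,dx\,dt\\
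 \le2\la T^2\int_{T^2-|x|^2<\la}f(u(T))\,dx .
\end{multline*}
For fixed $x$ we have $2t\,dt=ds$. So by Step 2, each term on the left is integrable up to $T=\I$. Likewise $\iint_{s<\la}tf(u)\,dx\,dt<\I$, so the right side tends to $0$ along some sequence $T\to\I$. Therefore
\begin{equation}\label{confineq}
 \int_0^\la sJ(w_s)\,ds\le\int_0^\la(\la-s)G(w_s)\,ds=:Y(\la).
\end{equation}

\emph{Step 4. Contradiction.} We have $\la Y'-Y=\int_0^\la sG(w_s)ds$. So \eqref{gap} and \eqref{confineq} give
\[
 \la Y'\le\theta Y,\qquad\theta=1+\frac1{1+\de}<2 .
\]
Thus $\la^{-\theta}Y(\la)$ is nonincreasing. It tends to $0$ as $\la\to0$, because $0\le Y\le E^\star\la^2/2$. Hence $Y=0$. So $u$ vanishes on $\{s<\la_0\}$, which contains all points with small $t$. This contradicts $E^\star>0$.
\end{proof}

\subsection{End of the proof}\label{end}
Suppose first that there is a critical element $u$ with $\mu=0$. It is global by Proposition \ref{cone}, so by Proposition \ref{soliton} the continuous function $h$ is unbounded on $[0,\I)$. Choose $t_n\to\I$ with $h(t_n)=\max_{[0,t_n]}h$, and let $U_n$ be the transform of $u$ by $(t_n,c(t_n),h(t_n))$. By Corollary \ref{compact}, the data of $U_n$ converge along a subsequence to those of a massless critical element $U$, which is again global.

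On $I_n=[-t_n/h(t_n),0]$ the scale function of $U_n$ is at most $1$, and $S(U_n;I_n)=S(u;[0,t_n])\to\I$. By continuous dependence, $\vec U_n\to\vec U$ and $S(U_n)$ stays bounded on every compact interval. So the intervals $I_n$ exhaust $(-\I,0]$, and the scale function of $U$ is at most $1$ there. This contradicts Proposition \ref{soliton} for $U(-t)$.

Hence every critical element $u$ has $\mu>0$. By Corollary \ref{compact}, $\mu h(t)$ then stays in a compact subset of $(0,\I)$, and the orbit of $u$ is precompact modulo translations. So $u$ is global by Lemma \ref{lwp}(1), and Proposition \ref{soliton} is contradicted once more.

There is therefore no critical element, and $S(u;\R)<\I$ for every solution in $\K^+$. By Lemma \ref{lwp}(3), all these solutions are global and scatter. Together with Lemma \ref{indep}, Lemma \ref{lwp}(1) and Section \ref{blow}, this proves Theorem \ref{main}. \qed

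\medskip
The proof gives two further conclusions. By Proposition \ref{inherit}, $S(u;\R)$ is bounded on $\K^+\cap\{E\le E_0\}$ for each $E_0<m$, so the uniform space-time bounds of \cite{IMN} are retained. Also, the mass $\mu=0$ was admitted throughout case (C), so we have proved scattering in $\K^+$ for the energy critical wave equation in every dimension $d\ge3$.

\appendix
\section{Table of notation}\label{table}
\begin{center}\small
\begin{tabular}{l|l|l}
$\HH$, $p$, $\mu$, $\om$, $\vec u$ & base space and exponent, mass, first order form & \S1.3\\
$g$, $G$, $K$, $m$, $V$ & functionals, threshold, envelope of $f''$ & \S1.3\\
tame set, $\W(E_0)$ & subcritical set, potential well & \S2.1, \S2.3\\
$L$, $Z$, $X$, $X'$, $\mathcal D$ & space-time norms, test functions & \S4.1\\
$\sigma$, $S$, $\Gamma$, $q$, $r$ & scattering size, maximal function, exponents & \S4.2\\
$U$, $a$, $\psi$ & bubble, its initial time, its incoming wave & \S5.1\\
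$E^\star$, $\ee$, $h(t)$, $c(t)$ & critical energy, density, scale, center & \S6
\end{tabular}
\end{center}

\end{document}
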